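# Network Operations Scheduling for Distributed Quantum Computing with a Guarantee Independent of Circuit Length

Claude

*Autonomous unpublished manuscript*

**Abstract.** A networked quantum computer must schedule the operations that supply entanglement to its nonlocal gates. Chandra, Kaur and Seshadreesan posed this task on a star network as a resource-constrained project scheduling problem (RCPSP), and compared an exact solver with a greedy rule on two four-qubit instances. We give a randomized polynomial-time scheduler with a guarantee for every circuit and every qubit budget. For $n$ data qubits on $k$ quantum processing units (QPUs), its expected makespan is within a factor $O(\log^2 n\log k)$ of the RCPSP optimum, however many gates the circuit has. The worst-case factor of the greedy rule is $\Theta(k)$, already for $n=O(k^2)$, so the improvement is exponential. The scheduler rounds a linear program using the distances from each gate to the wires of the circuit. We also show that a fixed power of $\log n$ is unavoidable unless NP has quasi-polynomial-time algorithms.

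**Index Terms:** Distributed Quantum Computing, RCPSP, Approximation Algorithms, Metric Embeddings, Greedy Algorithm

## I. Introduction

Distributed quantum computing (DQC) joins small QPUs into one large machine [1]. A compiler assigns the data qubits to QPUs, and each gate between two QPUs then consumes an entangled pair. A scheduler decides when the network produces these pairs. Communication qubits are scarce, so its decisions can dominate the running time.

Chandra, Kaur and Seshadreesan [2] studied this task for QPUs attached to a quantum switch. They solved an RCPSP formulation by integer programming. On a four-qubit Fourier transform, it beat a greedy rule with two QPUs and tied with four. Their exact method has no polynomial bound on its running time, and they give no bound on the makespan of the greedy one.

Known guarantees are limited. In a related model, Sundaram, Gupta and Ramakrishnan [3] obtain guarantees when the pairs are consumed in a total order or in no prescribed order. For general dependencies, the classical analysis of greedy scheduling [4] gives a factor linear in $k$. The problem also contains, up to constants, unit-length *unique-machine precedence scheduling* (UMPS), in which each job of a partial order must run on a prescribed machine. Davies et al. [5] conjectured that UMPS is NP-hard to approximate within a power of the number of jobs. Guruswami, Ren and Tang [6] recently proved polylogarithmic hardness, and report that known techniques do not seem to give any nontrivial approximation.

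This paper gives an $O(\log^2 n\log k)$-approximation for the problem of [2]. The factor depends only on the size of the computer, and not on the number $N$ of nonlocal gates. The same proof gives $O(\log^2 w\log k)$ for unit-length UMPS on $k$ machines when the partial order has width $w$. In particular, the conjecture above fails unless $\mathrm{NP}\subseteq\mathrm{BPP}$.

We use spreading constraints in the sense of Even, Naor, Rao and Schieber [7]. Projecting an embedding onto a random line and counting colliding tuples is Feige's approach to graph bandwidth [8]. Indexing coordinates by the sizes of balls comes from Bourgain [9] and from Krauthgamer, Lee, Mendel and Naor [10]. Applied directly, these methods depend on $N$ in three places: the embedding, a union bound over pairs, and the number of distance scales. Lemmas 2, 3 and 4 remove these dependences in turn.

Sec. II fixes the model and Sec. III describes the scheduler. Sec. IV analyzes it, compares it with the greedy rule, and proves lower bounds. Sec. V concludes.

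## II. Circuit and Network Representations

### A. The Circuit

A circuit of one- and two-qubit gates acts on $n$ data qubits, already partitioned among $k$ QPUs, where $2\le k\le n$. Let $J$ be its set of $N\ge1$ nonlocal gates, and let $J_v$ be those that involve QPU $v$. Write $x\prec y$ if the directed acyclic graph (DAG) of the circuit has a path from $x$ to $y$.

Assigning each gate to its lower-numbered qubit partitions $J$ into $w\le n$ nonempty chains $C_1,\dots,C_w$ of $\prec$. Our algorithm uses no other property of the order. It therefore also applies when further precedences are imposed, for example by a Gantt chart.

### B. The Network

The switch has $B\ge2$ communication qubits. QPU $v$ has $c_v\ge1$ communication qubits and $m_v\ge1$ memory qubits. As in [2], a gate $y$ between QPUs $u$ and $v$ needs two link-level entanglement (LLE) operations, a Swap and a Move. The demands are not tabulated in [2], and we charge each operation for the qubits it occupies.

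| Operation | Duration | Qubits occupied | Predecessors |
|---|---|---|---|
| LLE (one for $u$, one for $v$) | $\ell$ | one communication qubit at that QPU and one at the switch | none |
| Swap | $\sigma$ | two at the switch, and one communication qubit at each of $u,v$ | both LLEs |
| Move | $\mu$ | one communication and one memory qubit at each of $u,v$ | the Swap, and the Moves of all $x\prec y$ |

Durations are positive, and operations cannot be interrupted. A schedule is valid if it respects the precedences and the running operations never exceed a budget. Its least possible makespan, the RCPSP optimum, is denoted by OPT.

This formulation does not charge for qubits between operations. We call a schedule a *holding schedule* if it stays within budget even when communication qubits are held from the start of the LLE until the end of the Swap (at the switch) or of the Move (at a QPU). Put $\theta=(\ell+\sigma+\mu)/\mu$. In [2] all durations are equal, so $\theta=3$.

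## III. Network Operations Scheduling

### A. Scheduling the Moves in Rounds

The main difficulty is to order the Moves. Let $b_v=\min(c_v,m_v)$. Treat each gate as a job of length 1, subject to $\prec$, with at most $b_v$ jobs of $J_v$ running at once. Let $T^*$ be the optimum of this problem, with real start times allowed. The Moves of any valid schedule solve it after rescaling time, so
$$\mu T^*\le \mathrm{OPT}. \tag{1}$$

A *round sequence* is an ordered partition of $J$ in which each part, or round, has at most $b_v$ gates of each $J_v$, and $x$ is in an earlier round than $y$ whenever $x\prec y$. We look for a short one.

### B. A Linear Relaxation

The variables are a horizon $T$, times $\tau_x$, and a pseudometric $d$ on $J$. We minimize $T$ subject to
$$0\le\tau_x\le T-1,\qquad |\tau_x-\tau_y|\le d(x,y)\le T \qquad (x,y\in J), \tag{2}$$
$$d(x,y)=\tau_y-\tau_x\ge1\qquad(x\prec y), \tag{3}$$
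$$\sum_{y\in S}d(x,y)\ge\frac{|S|^2}{4b_v}-\frac{|S|}{2}\qquad(x\in J,\ S\subseteq J_v). \tag{4}$$
A violated constraint (4) can be found by sorting distances, so the ellipsoid method solves the program in polynomial time. Fix an optimal solution.

**Lemma 1.** We have $T\le T^*\le N$, $N\le wT$ and $|J_v|\le6b_vT$. For all $x$, $v$ and $\rho\ge0$,
$$|\{y\in J_v:d(x,y)\le\rho\}|\le b_v(4\rho+2). \tag{5}$$

*Proof.* Consider the start times of an optimal unit-length schedule, with their absolute differences as distances. At most $b_v$ jobs of $J_v$ start in any half-open unit interval. Hence the $i$-th nearest of them to $x$ is at distance at least $i/(2b_v)-1/2$. Summing gives (4), and (2) and (3) are immediate. Thus $T\le T^*$, and serial execution gives $T^*\le N$.

If $S$ is the set in (5), then (4) gives $|S|\rho\ge|S|^2/(4b_v)-|S|/2$, which proves (5). Taking $\rho=T\ge1$ bounds $|J_v|$. By (2) and (3), each chain has at most $T$ gates. ∎

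### C. Coordinates from Distances to Chains

Let $h=\lfloor\log_2w\rfloor+1$ and $\delta_j(x)=\min_{z\in C_j}d(x,z)$. For $0\le t<h$, let $R_t(x)$ be the $2^t$-th smallest of $\delta_1(x),\dots,\delta_w(x)$. Thus $R_0(x)=0$. Set $R_h(x)=\infty$.

For $1\le j\le w$, $1\le t\le h$ and $0\le s\le\lceil\log_2T\rceil$, define
$$\varphi_{j,t,s}(x)=2^{-t/2}\,\big|\,I_s\cap[\delta_j(x),R_t(x)]\,\big|,\qquad I_s=[2^{s-1},2^s].$$
Here $|\cdot|$ is length, and an interval with reversed endpoints is empty. Let $\Phi(x)$ be the vector of all these coordinates.

**Lemma 2.** For all $x,y,s$:

(a) $\|\Phi(x)-\Phi(y)\|_2^2\le8h\,d(x,y)^2$.

(b) If $\nu$ of the radii $R_1(x),\dots,R_{h-1}(x)$ lie in $I_s$, then $\sum_{j,t}\varphi_{j,t,s}(x)^2\ge4^s/(8(1+\nu))$.

(c) $\varphi_{j,t,s}(x)=0$ whenever $\delta_j(x)\ge2^s$.

*Proof.* (a) The functions $\delta_j$ are 1-Lipschitz, and so are their order statistics. For fixed $j$ and $t$, the intervals $[\delta_j,R_t]$ at $x$ and at $y$ therefore differ in a set of length at most $2d(x,y)$. The $I_s$ have disjoint interiors, so
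$$\sum_s\big(\varphi_{j,t,s}(x)-\varphi_{j,t,s}(y)\big)^2\le4\cdot2^{-t}d(x,y)^2.$$
At each of the two points, fewer than $2^t$ chains have $\delta_j<R_t$. Hence each $t$ contributes at most $8d(x,y)^2$.

(b) The lengths $\lambda_t=|I_s\cap[R_{t-1}(x),R_t(x)]|$ sum to $2^{s-1}$, and at most $1+\nu$ of them are nonzero. For each $t$, at least $2^{t-1}$ chains have $\delta_j(x)\le R_{t-1}(x)$, and each of these has $\varphi_{j,t,s}(x)^2\ge2^{-t}\lambda_t^2$. The sum in (b) is thus at least $\frac12\sum_t\lambda_t^2$. The Cauchy–Schwarz inequality gives the claim.

(c) This is immediate from the definition. ∎

### D. The Algorithm

**Algorithm 1: Scheduling the Moves**

1. Solve (2)–(4) and compute $\Phi$.
2. Draw a vector $Z$ of independent standard Gaussians, and put $g(x)=\langle Z,\Phi(x)\rangle/(100h)$.
3. Call $x$ *good* if $|g(x)-g(y)|\le d(x,y)/2$ for all $y\in J$, and *bad* otherwise.
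4. Put $\tilde g(x)=\min_{y\text{ good}}\big(g(y)+d(x,y)/2\big)$, or $\tilde g=0$ if no gate is good.
5. Place each gate $x$ in *slot* $\lfloor2(\tau_x+\tilde g(x))\rfloor$.
6. Process the nonempty slots in increasing order, using new rounds for each. Put each good gate in the first round of its slot that has room at its QPUs. Then give each bad gate of the slot its own round.

As is usual for Gaussian rounding, we count real arithmetic and Gaussian sampling at unit cost. The running time is polynomial.

Step 4 is McShane's extension [11]: $\tilde g$ is $\frac12$-Lipschitz and equals $g$ on good gates. If $x\prec y$, then by (3) the value of $\tau+\tilde g$ at $y$ exceeds that at $x$ by at least $1/2$. So $y$ lies in a later slot, and the output is always a round sequence. By (2), the values of $2(\tau+\tilde g)$ span at most $3T-2$, so at most $3T$ slots are nonempty.

## IV. Results

**Theorem 1.** There is a randomized polynomial-time algorithm that, for every circuit, partition, choice of budgets and choice of durations, returns a valid schedule with expected makespan
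$$O(\log^2n\,\log k)\cdot\mathrm{OPT}.$$
It can instead return a holding schedule with expected makespan $O(\theta\log^2n\log k)\cdot\mathrm{OPT}$.

For the durations of [2], holding therefore changes only the constant. Theorem 1 follows from a statement about partial orders.

**Theorem 2.** Let a partial order $J$ be partitioned into $w$ chains, and let each element belong to at most two of $J_1,\dots,J_k$. Algorithm 1 returns $O(\log^2(2w)\log(2k))\,T^*$ rounds in expectation.

By Dilworth's theorem, $w$ can be taken to be the width of the order. Unit-length UMPS is the case of disjoint sets $J_v$ with $b_v=1$.

### A. Few Gates Are Bad

Since $N$ may be arbitrarily large compared with $w$, a union bound over pairs of gates is not available. We use the covering argument behind the Hardy–Littlewood maximal inequality along the chains.

**Lemma 3.** The expected number of bad gates is at most $4T$.

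*Proof.* By Lemma 2(a), $g(x)-g(y)$ is a centered Gaussian with standard deviation at most $\eta\,d(x,y)$, where $\eta^2=8/(10^4h)$. We have $e^{-1/(512\eta^2)}\le e^{-2h}\le w^{-2}$. The Gaussian tail bound therefore gives, for $\xi\ge0$,
$$\Pr\big[|g(x)-g(y)|>(\tfrac1{16}+\xi)\,d(x,y)\big]\le w^{-2}e^{-\xi^2/(2\eta^2)}. \tag{6}$$

For each $x$ and $j$, fix a gate $z_j(x)\in C_j$ nearest to $x$. Call $x$ *exceptional* if $|g(x)-g(z_j(x))|>\delta_j(x)/4$ for some $j$. By (6), the expected number of exceptional gates is at most $N/w\le T$.

For consecutive gates $z\prec z'$ of a chain, place the mass
$$\max\{0,\ |g(z)-g(z')|-d(z,z')/16\}$$
at the point $\tau_z$ of the real line. Let $\mathcal E$ be the total mass over all chains. The distances between consecutive gates sum to at most $T$ on each chain. Integrating (6) gives
$$\mathbb E\,\mathcal E\le wT\cdot w^{-2}\,\eta\sqrt{\pi/2}\le T/(25w).$$

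Let $x$ be bad but not exceptional. Choose $y$ with $|g(x)-g(y)|>D/2$, where $D=d(x,y)$. Let $C_j$ be the chain of $y$ and let $z=z_j(x)$. Then $d(x,z)\le D$, and so $|g(z)-g(y)|>D/4$.

Both $\tau_z$ and $\tau_y$ lie in $W_x=[\tau_x-D,\tau_x+D]$. Since $z\ne y$, we have $|W_x|\ge1$. The steps of $C_j$ between $z$ and $y$ have total length at most $2D$. Hence $W_x$ carries mass greater than $D/4-2D/16=|W_x|/16$.

Take a minimal subfamily of these intervals with the same union. No point lies in three of its members, so their total length is at most $32\mathcal E$. An interval $W$ of length at least 1 contains the times of at most $2|W|$ gates of each chain. Thus at most $64w\mathcal E$ gates are bad but not exceptional, and the expectation of this number is less than $3T$. ∎

### B. Few Good Gates Share a Slot

Call $x$ and $y$ *concurrent* if $|\tau_x-\tau_y|\le(1+d(x,y))/2$. This property does not depend on $Z$, and any two good gates in one slot have it.

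Suppose $x$ and $y$ are concurrent, and let $z,z'$ be their nearest gates on $C_j$. By (2) and (3),
$$d(z,z')=|\tau_z-\tau_{z'}|\le\delta_j(x)+|\tau_x-\tau_y|+\delta_j(y).$$
The triangle inequality then gives $d(x,y)\le2\delta_j(x)+2\delta_j(y)+(1+d(x,y))/2$. So if $d(x,y)\ge16$, every chain satisfies
$$\delta_j(x)+\delta_j(y)\ge\frac{d(x,y)-1}{4}>\frac{d(x,y)}8. \tag{7}$$

Let $\gamma(x,\rho)$ be the number of indices $1\le t<h$ with $\rho/64\le R_t(x)\le2\rho$. Define
$$K(x,y)=\begin{cases}1,&d(x,y)<16,\\[2pt] 2600\,h\,\gamma(x,d(x,y))/d(x,y),&d(x,y)\ge16.\end{cases}$$
For fixed $x$, the second expression vanishes outside $O(h)$ distance scales. This is what keeps the number of scales out of the bound.

**Lemma 4.** (a) For all $x$ and $v$, $\sum_{y\in J_v}K(x,y)\le\Lambda b_v$, where $\Lambda=66+63\cdot2600\,h^2$.

(b) Let $x_1,\dots,x_r$ be pairwise concurrent gates, with repetitions allowed. There is a rooted tree on $\{1,\dots,r\}$ such that
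$$\Pr\big[\text{all }\lfloor2(\tau_{x_p}+g(x_p))\rfloor\text{ are equal}\big]\le\prod_{p\text{ parent of }q}K(x_p,x_q).$$

*Proof.* (a) By (5), gates at distance less than 16 contribute at most $66b_v$. Among the other gates, an index $t$ is counted only if $R_t(x)/2\le d(x,y)\le64R_t(x)$. These distances are covered by seven ranges $[\rho,2\rho]$ with $\rho\ge16$. By (5), the sum of $1/d(x,y)$ over one range is at most $b_v(8\rho+2)/\rho\le9b_v$. Summing over ranges and over $t$ proves (a).

(b) We use induction on $r$, the case $r=1$ being trivial. Let $x,y$ be two entries of the tuple at minimum distance $D$. If $D<16$, apply the induction hypothesis without the entry $y$, and attach it as a child of $x$.

Suppose $D\ge16$. The sets
$$A_x=\{j:\delta_j(x)\le D/16\},\qquad A_y=\{j:\delta_j(y)\le D/16\}$$
are nonempty, and they are disjoint by (7). Say $|A_x|\le|A_y|$, and choose $t$ with $|A_x|<2^t\le2|A_x|$. Then $1\le t<h$. All chains in $A_x\cup A_y$ are within $17D/16$ of $x$, so $D/16<R_t(x)\le17D/16$. Thus $\gamma(\cdot,D)$ is positive at one of the two gates. Exchanging their names if necessary, we may assume
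$$\gamma:=\gamma(x,D)\ge\max\{1,\gamma(y,D)\}.$$

Choose $s\ge0$ with $D/32<2^s\le D/16$. Let $P$ be the set of coordinates $(j,t,s)$ with this $s$, with $j\in A_y$, and with any $t$. By Lemma 2(c), $P$ contains every nonzero coordinate of $\Phi(y)$ at scale $s$. Since $I_s\subseteq[D/64,2D]$, Lemma 2(b) shows that the squares of these coordinates sum to at least
$$\frac{4^s}{16\gamma}\ge\frac{D^2}{128^2\gamma}.$$
Every other entry $z$ has $d(z,y)\ge D$. For $j\in A_y$, (7) then gives $\delta_j(z)>D/16\ge2^s$. Hence $\Phi(z)$ vanishes on $P$.

Condition on the Gaussians outside $P$. This fixes $g$ at all other entries, while $g(y)$ remains Gaussian with standard deviation at least $D/(12800\,h\sqrt\gamma)$. If the other entries have a common value of $\lfloor2(\tau+g)\rfloor$, then $y$ shares it only when $g(y)$ falls in a given interval of length $1/2$. This has probability at most
$$\frac{12800\,h\sqrt\gamma}{2\sqrt{2\pi}\,D}\le K(x,y).$$
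Apply the induction hypothesis to the other entries, and attach $y$ as a child of $x$. ∎

### C. The Approximation Guarantee

*Proof of Theorem 2.* Let $X_{v,i}$ be the number of good gates of $J_v$ in slot $i$, and let $Y_i=\max_vX_{v,i}/b_v$. In Step 6, a good gate finds at most $2Y_i$ rounds full at one of its QPUs. The good gates of slot $i$ therefore use at most $2Y_i+1$ rounds.

Put $r=\lceil\log_2k\rceil+1$. The sum $\sum_iX_{v,i}^r$ counts the $r$-tuples of good gates of $J_v$ that share a slot. Every such tuple is pairwise concurrent and satisfies the event in Lemma 4(b).

For a fixed rooted tree, the products in Lemma 4(b) sum to at most $|J_v|(\Lambda b_v)^{r-1}$ over all tuples in $J_v^r$. To see this, sum out one leaf at a time using Lemma 4(a). There are $r^{r-1}$ rooted trees, so Lemma 1 gives
$$\mathbb E\sum_iY_i^r\le\sum_v\mathbb E\sum_i(X_{v,i}/b_v)^r\le6kT(r\Lambda)^{r-1}.$$

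For $\lambda=2r\Lambda$ we have $Y_i\le\lambda+Y_i^r/\lambda^{r-1}$. Summing over the at most $3T$ nonempty slots,
$$\mathbb E\sum_iY_i\le6r\Lambda T+6kT/2^{r-1}\le(6r\Lambda+6)T.$$
Together with Lemma 3, this bounds the expected number of rounds by $(12r\Lambda+19)T=O(h^2r)\,T^*$. ∎

*Proof of Theorem 1.* Let $Q$ be the number of rounds. By (1) and Theorem 2, $\mu\,\mathbb EQ=O(\log^2n\log k)\,\mathrm{OPT}$.

Put $\beta=\lfloor B/2\rfloor\ge B/3$. Counting occupied qubit time at each QPU and at the switch gives
$$(\ell+\sigma)|J_v|/c_v\le\mathrm{OPT},\qquad(\ell+\sigma)N/\beta\le\tfrac32\mathrm{OPT}.$$
A *batch* is a set of at most $\beta$ gates with at most $c_v$ in each $J_v$. Its LLEs and Swaps can be completed in time $\ell+\sigma$.

Form batches by putting each gate in the first batch with room. A gate between $u$ and $v$ is rejected by at most $|J_u|/c_u+|J_v|/c_v+N/\beta$ batches. All batches therefore finish within time $\frac92\mathrm{OPT}$. Running the Moves afterwards, round by round, adds $\mu Q$.

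For a holding schedule, treat one round at a time. Split it into as few batches as possible, run them consecutively, and then run all its Moves together. The waiting pairs fit because $b_v\le c_v$. The total time is at most
$$(\ell+\sigma)(Q+N/\beta)+\mu Q\le\theta\mu Q+\tfrac32\mathrm{OPT}.\qquad∎$$

### D. Comparison with the Greedy Algorithm

At time 0 and whenever an operation ends, the greedy rule scans the ready operations and starts each one that fits. The scanning order is not fixed in [2]. We consider two usual priorities on gates: circuit order, and longest remaining chain of nonlocal gates first.

The following construction turns a DAG into a circuit.

**Lemma 5.** Consider a DAG with $N$ vertices and $E$ arcs, in which each vertex is labeled by a pair of QPUs and the two ends of each arc share a QPU. Its transitive closure is the order $\prec$ of a circuit on $2N+E$ qubits.

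*Proof.* Give each vertex a private qubit on each of its QPUs. Give each arc a private qubit on a shared QPU. For each vertex in topological order, first apply local gates between its qubits and those of its incoming arcs. Then apply its nonlocal gate, and then local gates with the qubits of its outgoing arcs. Each arc qubit is used exactly twice, so it transmits only the dependency from its tail to its head. ∎

**Theorem 3.** The greedy makespan is at most $(2k+3)\,\mathrm{OPT}$. For both priorities, there are instances with equal durations and $n=O(k^2)$ on which it is at least $\frac{k-1}{15}\mathrm{OPT}$.

*Proof.* The upper bound is the standard list-scheduling argument. Start from the last operation to finish and repeatedly pass to the last-finishing predecessor. At every moment, some operation on this path is running, or is ready but does not fit. The first case takes total time at most OPT. In the second, either one of the $2k$ QPU budgets is exhausted or at least $B/2$ switch qubits are busy. By counting qubit time, this lasts at most $(2k+2)\,\mathrm{OPT}$ in total.

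For the lower bound, take unit durations, $c_v=m_v=1$ and $B=k$. Stage $i$, for $1\le i<k$, consists of gates between QPUs $i$ and $i+1$. It has $k$ *bulk* gates, one *key* gate, and two *tail* gates $z_i\prec z_i'$. The other arcs are as follows.

- The key gate precedes the bulk and key gates of the next stage.
- The bulk gates precede $z_i$.
- The gate $z_i'$ precedes $z_{i+1}$.

Apply Lemma 5, listing the bulk gates of each stage before its key gate. The longest chain from a bulk gate of stage $i$ has $2(k-i)+1$ gates, and that from the key gate has at most $2(k-i)$. Both priorities thus prefer the bulk gates.

Within a stage, bulk and key gates have the same demands and the same predecessor gates. By induction along LLE, Swap and Move, each operation of a bulk gate is ready whenever the corresponding operation of the key gate is. It is scanned first, so it starts no later. The Moves of one stage exclude each other, and the next stage waits for the key Move. Hence all $(k-1)(k+1)$ bulk and key Moves run one after another.

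A better schedule runs the key gates first, then the bulk gates of all odd stages in parallel, then those of all even stages, and finally the tail gates. Each gate takes three time units, so this needs at most $3[(k-1)+2k+2(k-1)]<15k$. ∎

On these instances, the factor in Theorem 1 is $O(\log^3k)$.

### E. Limits on Efficient Scheduling

Guruswami, Ren and Tang [6] prove two results for unit-length UMPS. Every constant-factor approximation is NP-hard. Moreover, unless NP has deterministic quasi-polynomial-time algorithms, no polynomial-time algorithm achieves a certain fixed positive power of the logarithm of the instance size. Zuckerman [12] proves that approximating the chromatic number of a $V$-vertex graph within $V^{1-\varepsilon}$ is NP-hard for every $\varepsilon>0$.

**Theorem 4.** (a) Even with equal durations, and with or without holding, approximating the optimal makespan within any constant is NP-hard. For some $\kappa>0$, no deterministic polynomial-time algorithm achieves the factor $(\log n)^\kappa$ unless NP has quasi-polynomial-time algorithms.

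(b) With arbitrary durations, approximating the best holding schedule within $\max(n,\theta)^{1/4-\varepsilon}$ is NP-hard for every $0<\varepsilon<1/4$.

Part (b) shows that the holding bound in Theorem 1 must depend polynomially on $\theta$. Reductions from coloring were used earlier for shop scheduling in [13].

*Proof.* (a) Take a UMPS instance with $E$ arcs and optimum $U$, and let $M=E+1$. Give each machine its own pair of QPUs. Use unit durations, $c_v=m_v=1$ and $B=k$. Replace each job by a chain of $M$ gates on the pair of its machine. For each arc, join the end of one chain to the start of the other. If the machines differ, do so through a connector gate acting on one QPU of each pair. Lemma 5 gives a circuit of polynomial size.

Simulate each step of an optimal UMPS schedule in time $3M$, and run the connectors one at a time between steps. This is a holding schedule of length at most $3(MU+E)\le6MU$.

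Conversely, take any valid schedule of length $C$, and divide time into cells of length $M/3$. The *window* of a job runs from the start of its first Move to the end of its last. Its Moves take three cell lengths in total, and the window cuts at most two cells. So at least one cell length of its Move time lies in cells wholly inside the window.

Moves on one machine do not overlap. Any $p$ jobs of that machine therefore have at least $p$ such cells between them, and Hall's theorem assigns them distinct cells. Windows respect the precedences, so this is a UMPS schedule of length at most $3C/M$. An $\alpha$-approximation for our problem thus gives an $18\alpha$-approximation for UMPS, and (a) follows from [6].

(b) Take a graph with $V$ vertices, at least one edge, and chromatic number $\chi$. A central QPU holds one data qubit per vertex. For each edge $e$ and each $1\le i\le V^2$, create a QPU $(e,i)$ with unit budgets and one data qubit for each end of $e$. The central qubit of each vertex interacts once with each of that vertex's qubits in these QPUs, in order of increasing $i$. The order $\prec$ is then one chain per vertex, and $N\le V^4-V^3$.

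Give the central QPU and the switch budgets of $2N$. Set $\ell=N$ and $\sigma=\mu=1$. Then $\theta=N+2$ and $n=N+V$ are at most $V^4$.

For an independent set of vertices, we can run all LLEs together, then all Swaps, and then the Moves one by one. So there is a holding schedule of length at most $2\theta\chi$.

Conversely, given a holding schedule of length $C$, label each gate by $\lfloor f/\theta\rfloor$, where $f$ is the time at which its Move ends. The labels lie in $\{1,\dots,\lfloor C/\theta\rfloor\}$ and do not decrease along a chain. The two gates at $(e,i)$ hold its only communication qubit for disjoint intervals of length at least $\theta$, so their labels differ.

If $C/\theta\le V$, there are fewer than $V^2$ label changes over all chains. For some $i$, each vertex therefore has a single label on its gates of index $i$. These labels give a proper coloring with at most $C/\theta$ colors. If $C/\theta>V$, such a coloring is trivial. An $\alpha$-approximation thus colors the graph with at most $2\alpha\chi$ colors, and (b) follows from [12]. ∎

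## V. Summary, Conclusions and Outlook

Network operations on a star can be scheduled in polynomial time within an expected factor $O(\log^2n\log k)$ of the RCPSP optimum, for circuits of any length. For the durations used in [2], this remains true when qubits must be held between operations. The greedy rule can lose a factor linear in $k$. Under the assumption in Theorem 4(a), the polylogarithmic form of our guarantee cannot be improved by a deterministic polynomial-time algorithm.

These are worst-case results. The constants are large and have not been optimized, and we report no experiments. Running the greedy rule as well and keeping the shorter schedule preserves the guarantee and never does worse than greedy.

The exact power of the logarithm remains open. It would also be useful to avoid solving the linear program, to allow probabilistic link generation, and to choose the partition together with the schedule.
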